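\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Aa}{\mathscr{A}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\ns}{\nabla^{\mathrm{s}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\scal}{\mathrm{scal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{prop*}{Proposition}
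\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The semiclassical Einstein--Dirac equations]{The Cauchy Problem for the Semiclassical Einstein--Dirac Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C47, 58J45, 81T20, 35Q76}
\keywords{Dirac operator, Feynman propagator, Hadamard expansion, Riesz distribution, semiclassical Einstein equation, Nash--Moser iteration}

\begin{document}

\begin{abstract}
The regular part of a Feynman propagator of the Dirac operator defines a current, whose divergence is the Lorentzian index density, and a stress tensor, which is the source in the semiclassical Einstein equation.
We prove that the Cauchy problem for this equation has a unique smooth solution for a short time.
The result holds in four dimensions, for a Dirac field of any mass and any compact Cauchy hypersurface, with one value of one renormalization constant excluded.
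No symmetry, analyticity, smallness or ultraviolet cutoff is assumed.
The proof rests on a description of the linearized stress tensor on an arbitrary spacetime in terms of derivatives of the Riesz distributions.
We also construct large families of Cauchy data without symmetry.
\end{abstract}

\maketitle

\section*{Introduction}

Choquet-Bruhat's solution of the Cauchy problem for the Einstein equations \cite{CB} is the foundation of mathematical relativity.
It shows that matter and geometry at one instant determine a spacetime.
The theorem concerns classical matter.
\smallskip

For quantized matter there is a detailed theory as long as the spacetime is prescribed.
B\"ar and Strohmaier showed that the chiral charge created by a time-dependent geometry is governed by the index of the Lorentzian Dirac operator \cite{BS19,BS16}.
Their theorem has been extended, for instance, to infinite times \cite{SW} and to group actions \cite{IR}.
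In its local form \cite{BS} one subtracts the Hadamard expansion from a Feynman propagator and restricts the rest to the diagonal.
This gives a current whose divergence is the index density.
\smallskip

The created particles also carry energy, so they act back on the geometry which creates them.
The same subtraction defines their stress tensor $\TT$, and the back-reaction is described by the \emph{semiclassical Einstein equation}
\begin{equation}\label{eq:SCE}
\kappa\,\Ein+\lambda g+\alpha\,\mathsf A+\beta\,\mathsf B=\TT ,
\end{equation}
see \cite{Wa,FW}.
Here $\Ein$ is the Einstein tensor, $\mathsf B$ is the Bach tensor, and $\mathsf A$ is proportional to the variation of $\int\scal^2$.
The last two terms have to be allowed because $\TT$ is only defined up to their addition.
\smallskip

Equation \eqref{eq:SCE} is not a differential equation.
The value of $\TT$ at a point depends on the metric in its causal past.
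This nonlocal dependence is logarithmically stronger than the fourth-order terms on the left, and some components of it are very singular along the light cone.
Existence theorems are known for Robertson--Walker spacetimes \cite{PS,GoS,MPS}, for highly symmetric static spacetimes \cite{Sa}, and for conformally invariant fields within a fixed conformal class \cite{JM}.
The general initial value problem is formulated in \cite{JKMS}, where its well-posedness is conjectured.
To our knowledge, no existence or uniqueness theorem without such restrictions has been available in four dimensions.
\smallskip

The present paper proves such a theorem for the Dirac field.
There are two main steps.
\smallskip

(1)
We determine the linearization of \eqref{eq:SCE} at an arbitrary metric and Hadamard state.
On Minkowski space it was found by Horowitz \cite{Ho} and involves the retarded operator $\log\Box$.
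On a curved spacetime we replace this operator by $L=-Q$, where $Q$ is the derivative of the Riesz distributions with respect to their parameter which is used in the proof of the local index theorem \cite[Lemma~A.6]{BS}.
Propositions~\ref{prop:L} and \ref{prop:structure} give precise meaning to the following statement.

\begin{prop*}
Modulo symmetrized derivatives of $1$-forms, the linearization of \eqref{eq:SCE} in the direction $h$ is
$$
(cL+c_1)\big(\Box^2h-\tfrac13\,g\,\Box\rho\big)+\alpha\, g\,\Box\rho+\dots,
\qquad \rho=\Box\tr h+\dv\dv h,
$$
with constants $c\neq0$ and $c_1$.
The operator $cL+c_1$ has a retarded inverse.
After applying it, the omitted terms are small compared to $\Box^2h$ and $\Box\rho$ in Sobolev norms with an exponential weight in time.
\end{prop*}

(2)
We solve the linearized equation.
The most singular terms on the light cone are among the symmetrized derivatives discarded above, and they are never estimated directly.
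The conservation law and the trace anomaly force their sum to vanish up to a quadratic error.
A Nash--Moser iteration then yields Theorem~\ref{thm:main}:

\begin{theorem*}
Let $\Sigma$ be a closed $3$-dimensional spin manifold and let $\alpha\neq0$.
Let a smooth metric $-dt^2+g_t$ near $\{0\}\times\Sigma$ and a Hadamard state of the Dirac field of mass $m\ge0$ be given which satisfy \eqref{eq:SCE} to infinite order at $t=0$.

Then, for some $T>0$, there is exactly one smooth metric of this form on $[-T,T]\times\Sigma$ which has the same Taylor series at $t=0$ and which solves \eqref{eq:SCE} for the state with the same Cauchy data.
\end{theorem*}

The whole Taylor series enters because the Hadamard condition on the state involves all derivatives of the metric along $\Sigma$.
The hypothesis plays the role of the constraint equations.
We do not classify its solutions, but we show that there are many: in a small deformation of the Einstein static universe, the Taylor series of the conformal class of $g_t$ can be prescribed freely.
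The theorem says nothing about long times or about the case $\alpha=0$.
\smallskip

Several ideas are taken from earlier work.
The inversion of the logarithmic operator is the key to the cosmological result of Meda, Pinamonti, and Siemssen \cite{MPS}, where it acts on functions of time only.
Treating the scalar curvature as an independent unknown goes back to Noakes \cite{No} in classical fourth-order gravity.
Local terms are identified by the scaling argument of Hollands and Wald \cite{HW}, see also \cite{KM}.
\smallskip

The paper is organized as follows.
Section~\ref{sec:setup} fixes the setup.
Section~\ref{sec:kernels} treats operators built from Riesz distributions, in particular $L$.
In Section~\ref{sec:stress} we estimate the stress tensor as a function of the metric and compute its linearization.
The linearized equation is solved in Section~\ref{sec:linear}, and Section~\ref{sec:main} contains the proof of the main theorem.
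Cauchy data are constructed in the appendix.

\section{The setup}\label{sec:setup}

\subsection{Conventions}
Let $\Sigma$ be a closed $3$-dimensional spin manifold, identified with $\{t=0\}$ in $X=\R\times\Sigma$.
Metrics have signature $(-,+,+,+)$, and the level sets of $t$ are spacelike.
A metric is \emph{Gaussian} if it has the form $-dt^2+g_t$.

We put $\Box=-\nabla^a\nabla_a$ and write $\ns Y$ for the symmetrized derivative of a $1$-form $Y$.
For functions $f$ and symmetric $2$-tensors $h$ let
$$
\Theta f=g\,\Box f+\nabla\nabla f,\qquad \Theta^*h=\Box\tr h+\dv\dv h .
$$
The variation of $\scal$ in the direction $h$ is $\Theta^*h-\langle\Ric,h\rangle$, and
\begin{equation}\label{eq:ident}
\begin{gathered}
\tr\Theta f=3\Box f,\qquad \dv\Theta f=\Ric(\nabla f),\\
2\dv\ns Y=-\Box Y+\nabla\dv Y+\Ric(Y),\qquad
\dv\dv\ns Y=-\Box\dv Y+\dv\Ric(Y).
\end{gathered}
\end{equation}
We normalize $\mathsf A=\Theta\,\scal-\scal\cdot\Ric+\frac14\scal^2g$.
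Then $\mathsf A$ and $\mathsf B$ are divergence free, $\tr\mathsf A=3\Box\,\scal$, and $\tr\mathsf B=0$.

For nearby points $x,y$, with time coordinates $t,t'$, let $\sigma(x,y)$ be half the signed squared geodesic distance and let $\Gamma=-2\sigma$.
Indices on $\sigma$ denote covariant derivatives, and primed indices refer to $y$.
Recall that
$$
\sigma^a\sigma_a=2\sigma,\qquad \sigma^a\sigma_{ab}=\sigma_b,\qquad \sigma_{ab}=g_{ab}+O(|x-y|^2).
$$
Square brackets denote restriction to the diagonal.

\subsection{Hadamard states and the stress tensor}
Let $D=\gamma^a\nabla_a+m$ be the Dirac operator and $G_\ret,G_\adv$ its Green's operators.
We regard spinors as half-densities and identify the spinor bundles of nearby metrics as in \cite{BGM}.
Then the variation $\dot D$ of $D$ in the direction $h$ is a nonzero constant multiple of $h^{cd}\gamma_c\nabla_d+\nabla_d\circ h^{cd}\gamma_c$.

A \emph{state} is given by an operator $0\le C\le1$ on the $L^2$-spinors over $\Sigma$.
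Its two-point function $S^+$ is $G_\ret-G_\adv$ followed by the map on solutions which acts as $C$ on Cauchy data.
Put $S^-=S^+-(G_\ret-G_\adv)$.
The state is \emph{Hadamard} if $G_\adv+S^+$ is a Feynman propagator.
We use the following known facts.

\begin{enumerate}[(F1)]
\item
A state which is Hadamard near one Cauchy hypersurface is Hadamard everywhere \cite{SV}, \cite[Prop.~3.3]{BS}.
\item
For a Hadamard state we have, near the diagonal,
$$
S^\pm=H^\pm+W^\pm,\qquad H^\pm=(m-\gamma^a\nabla_a)\big(U\sigma_\pm^{-1}+V\log\sigma_\pm\big),
$$
where $\sigma_\pm=\sigma\pm i0(t-t')$.
Here $U$ is a nowhere vanishing function times parallel transport, and $V$ is a finite sum of Hadamard coefficients times powers of $\sigma$.
Both preserve chirality.
Moreover, $H^+-H^-=G^0_\ret-G^0_\adv$, where $G^0_{\ret/\adv}$ are the truncated Hadamard expansions of the Green's operators.
Given $N$, the kernels $W^\pm$ and $G_{\ret/\adv}-G^0_{\ret/\adv}$ are $C^N$ if $V$ has sufficiently many terms.
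See \cite{SV}, \cite[App.~A]{BS}, and \cite[Ch.~2]{BGP}.
\item
The stress tensor has the form
\begin{equation}\label{eq:T}
\TT_{ab}=c_0\tr\big[\gamma_{(a}(\nabla_{b)}-\nabla_{b')})W^+\big]+\text{local terms},
\end{equation}
where $c_0\neq0$ and the local terms are universal polynomials of scaling weight $4$ in $m$, the curvature and its derivatives.
It is real and satisfies
\begin{equation}\label{eq:anomaly}
\dv\TT=0,\qquad \tr\TT=c_0'\,m\tr[W^+]+P(\mathrm{Riem},m)
\end{equation}
with a polynomial $P$, see \cite{DHP}.
The trace anomaly usually contains a multiple of $\Box\,\scal$.
We have removed it by adding a multiple of $\mathsf A$ to $\TT$, and this fixes the meaning of $\alpha$.
\end{enumerate}

Fix real constants $\alpha\neq0$, $\beta,\kappa,\lambda$ and put
$$
E(g,C)=\kappa\,\Ein+\lambda g+\alpha\,\mathsf A+\beta\,\mathsf B-\TT .
$$

\begin{definition}
A \emph{Cauchy datum} is a pair $(g_0,C)$ of a Gaussian metric near $\Sigma$ and a Hadamard state for it such that $E(g_0,C)$ vanishes to infinite order along $\Sigma$.
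A \emph{development} is a smooth Gaussian metric $g$ on $I\times\Sigma$, with $I\ni0$ an interval, which has the same Taylor series along $\Sigma$ as $g_0$ and satisfies $E(g,C)=0$.
\end{definition}

The state $C$ is Hadamard for every metric with this Taylor series.
To see this, change the metric on one side of $\Sigma$ at a time and apply (F1).
From now on we fix a Cauchy datum, extend $g_0$ to $X$, and write $E(g)=E(g,C)$.

\subsection{Norms}
Let $X_T=(-\infty,T]\times\Sigma$ with $T\le T_0\le1$.
Let $\FF_T$ be the space of smooth fields on $X_T$ which vanish for $t\le0$, and let $\|\cdot\|_s$ be the $H^s(X_T)$-norm.
We take components and derivatives $\partial$ in a fixed $t$-independent global frame, and $\partial^{\le k}f$ is the collection of all derivatives of order at most $k$.
An operator on $\FF_T$ is \emph{causal} if it descends to $\FF_{T'}$ for all $T'<T$.

Let $\Lambda\ge1$.
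A metric $g$ is \emph{$\Lambda$-regular} if it equals $g_0$ for $t\le0$ and, on $[-1,1]\times\Sigma$, lies in a fixed small $C^0$-neighborhood of $g_0$ and satisfies
$$
\|g-g_0\|_{C^{r_0+j}}\le K_j\Lambda^j\qquad\text{for all }j\ge0 .
$$
A coefficient $u$ on $X$ or on $X\times X$ is \emph{regular} if $\|u\|_{C^{100+j}}\lesssim\Lambda^j$ for all $j$.
We first fix a large $N$ in (F2), then a large $r_0$, and finally, given the $K_j$, a small $T_0$.
All causally related pairs in $[0,T_0]\times\Sigma$ then lie in a small neighborhood of the diagonal.
There the finitely many coefficients used below, such as $\sigma$, $U$, and $V$, are regular by the chain rule, because they arise from ordinary differential equations along geodesics.
We cut them off outside this neighborhood.

\emph{Implicit constants may depend on the $K_j$ and on Sobolev indices, but not on $g$, $\Lambda$, $T$, or the weight $\nu$ below.
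The letter $r$ denotes an exponent which may increase from line to line and does not depend on Sobolev indices.}

For $\nu\ge1$ and integers $s\ge0$ we also use
$$
|f|_{s,\Lambda}^2=\sum_{j\le s}\Lambda^{2(s-j)}\|e^{-\nu t}\partial^{j}f\|_0^2 .
$$
The function $e^{-2\nu t}$ is a superposition with positive coefficients of the characteristic functions of the $X_{T'}$.
Hence an estimate for a causal operator which is uniform in $T$ also holds with the weight, uniformly in $\nu$.

\subsection{Frequency decomposition}
Choose a Schwartz function on $\R$ with support in $[0,\infty)$, integral $1$, and vanishing higher moments \cite{Ry}.
Let $J_\mu$ be convolution in $t$ with its rescaling to length $1/\mu$, composed with a smooth spectral cutoff on $\Sigma$ at frequency $\mu$.
These operators are causal on $\FF_T$, and for $j\le k$
\begin{equation}\label{eq:J}
\|J_\mu f\|_k\lesssim\mu^{k-j}\|f\|_j,\qquad \|f-J_\mu f\|_j\lesssim\mu^{j-k}\|f\|_k .
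\end{equation}
When necessary, fields are continued beyond $t=T$ by Seeley's extension operator.

We say that $f$ has \emph{frequency $\mu$ and size $a$} if $\|f\|_j\lesssim a\mu^j$ for all $j$.
Every $h\in\FF_T$ is the sum of $h_\Lambda=J_\Lambda h$ and $h_\mu=(J_\mu-J_{\mu/2})h$, $\mu=2\Lambda,4\Lambda,\dots$.
For every $k$, the piece $h_\mu$ has frequency $\mu$ and size $\mu^{-k}(\|h\|_k+\Lambda^k\|h\|_0)$.

A continuous linear operator on $\FF_T$ is \emph{tame} if, for all $\mu\ge\Lambda$, it maps fields of frequency $\mu$ and size $1$ to fields of frequency $\mu$ and size $\mu^r$.
A causal operator $\RR$ is a \emph{remainder} if
\begin{equation}\label{eq:rem}
\|\RR h\|_0\lesssim\|h\|_2,\qquad \|\RR h\|_s\lesssim\|h\|_{s+2}+\Lambda^{s+2}\|h\|_0\quad\text{for all }s.
\end{equation}
Second-order differential operators with regular coefficients are remainders.

\begin{lemma}\label{lem:rem}
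A causal tame operator with $\|\RR h\|_0\lesssim\|h\|_{3/2}$ is a remainder.
\end{lemma}

\begin{proof}
Let $a_\mu$ be the above size of $h_\mu$ for $k=s+2$.
Then $\|\RR h_\mu\|_0\lesssim a_\mu\mu^{3/2}$ and $\|\RR h_\mu\|_j\lesssim a_\mu\mu^{j+r}$ for all $j$.
Interpolation with large $j$ gives $\|\RR h_\mu\|_s\lesssim a_\mu\mu^{s+7/4}$.
Now sum over $\mu$.
\end{proof}

\section{Retarded kernels and the logarithm of the wave operator}\label{sec:kernels}

Throughout this section $g$ is $\Lambda$-regular.
We identify operators with their kernels.
For a coefficient $u(x,y)$, the expression $uK$ denotes the pointwise product with the kernel $K$.

\subsection{Riesz distributions}
Let $R_z$, $z\in\mathbb C$, be the retarded Riesz distributions.
They are the entire continuation of
$$
R_z(x,y)=\frac{2^{-3-2z}}{\pi\, z!\,(z+1)!}\,\Gamma(x,y)^z\quad\text{ for $y$ in the causal past of $x$},
$$
extended by zero.
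By \cite[Prop.~1.4.2]{BGP}, $R_{-2}$ is the kernel $\delta$ of the identity, and
\begin{equation}\label{eq:Riesz}
d\Gamma\cdot R_z=(4z+8)\,dR_{z+1},\qquad
\Box R_{z+1}=\Big(1+\frac{\Box\Gamma-8}{4z+8}\Big)R_z .
\end{equation}
The derivatives may be taken in either variable.
For $k\ge2$ put $Q_k=\partial_zR_z|_{z=-k}$.
Off the diagonal, $Q_k$ is a nonzero multiple of $\delta^{(k-1)}(\Gamma)$ on the past cone.
We write
$$
Q=Q_2,\qquad L=-Q .
$$
On Minkowski space $R_z=\Box^{-z-2}$, so that $L=\log\Box$ and $Q_k=-L\Box^{k-2}$.
Differentiating \eqref{eq:Riesz} gives
\begin{equation}\label{eq:Q}
d\Gamma\cdot Q=4\,dR_{-1},\qquad d\Gamma\cdot Q_3=-4\,dQ+4\,d\delta .
\end{equation}
The components of $\partial_x\Gamma$ are coordinates transversal to the diagonal, and so are those of $\partial_y\Gamma$.
Hence a regular $u$ with $[u]=0$ can be written as $v\cdot\partial_x\Gamma$, or as $v\cdot\partial_y\Gamma$, with regular $v$.

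Let $\Aa$ be the class of sums of a kernel $uQ$ and a multiplication operator, both with regular matrix coefficients.
Let $\Aa_0$ be the class of all $uQ$ with $[u]=0$.

\begin{lemma}\label{lem:algebra}
Let $u$ be regular. Then:
\begin{enumerate}[(a)]
\item $uQ_3\in(uQ+\Aa_0)\Box+\Aa\,\partial^{\le1}$ and $uQ_3\in\Box(uQ+\Aa_0)+\partial^{\le1}\Aa$;
\item $uQ_4\in(uQ+\Aa_0)\Box^2+\Aa\,\partial^{\le1}\Box+\Aa\,\partial^{\le2}$;
\item if $[u]=0$, then $uQ_3\in\partial^{\le1}\Aa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $b=\Box\Gamma-8$ is $O(|x-y|^2)$.
By \eqref{eq:Riesz}, $R_{-3}$ and $R_{-4}$ are differential operators of order $2$ and $4$, and for $k=3,4$
$$
\Box Q_{k-1}=\Big(1+\frac b{8-4k}\Big)Q_k-\frac{4b}{(8-4k)^2}R_{-k}.
$$
The last term is a differential operator of order $2k-6$.
The factor in front of $Q_k$ is invertible and equals $1$ on the diagonal.
Solving for $Q_k$ and applying the Leibniz rule proves (a) and (b).
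Assertion (c) follows from \eqref{eq:Q}.
\end{proof}

\begin{lemma}\label{lem:half}
Let $u$ be regular and let $K$ be $R_z$ or $\partial_zR_z$ at $z=-1$ or $z=0$.
Then $u\,\partial^{k}K$, with derivatives in either variable, is tame.
For $k\le2$ it is uniformly bounded from $H^{3/2}$ to $L^2$.
The operators $uQ_k$ are tame as well.
\end{lemma}

\begin{proof}
In normal coordinates about $x$, each of these operators applies fixed distributions of finite order to $w\mapsto v(x,w)f(\exp_xw)$ with regular $v$.
Tameness follows from the chain rule.

Since $\partial_x\Gamma$ is a regular combination of $\partial_y\Gamma$, all derivatives can be taken in $y$.
It therefore suffices to show that $uK$ is bounded from $H^{-1/2}$ to $L^2$, and by causality we may do this on $X$, with $u$ of small support.
Let $I_\omega$ have the kernel $1_{t>t'}\,u\,e^{i\omega\Gamma}$, where $|\omega|\ge2$.
The mixed Hessian of $\Gamma$ is nondegenerate, and so is that of its restriction to a time slice.
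By H\"ormander's theorem \cite{Hoe}, $ue^{i\omega\Gamma}$ has $L^2$-operator norm $O(|\omega|^{-2})$ on $X$ and $O(|\omega|^{-3/2})$ on a slice.

Smoothing $1_{t>t'}$ at scale $\omega^{-2}$ changes $I_\omega$ by $O(\omega^{-2})$, by Schur's test.
After localization, the smoothed cutoff has a Fourier transform of $L^1$-norm $O(\log|\omega|)$.
Thus $\|I_\omega\|\lesssim|\omega|^{-2}\log|\omega|$.
Similarly $\|I_\omega\circ\partial\|\lesssim|\omega|^{-1}\log|\omega|$, where the bound on slices is used when the derivative hits $1_{t>t'}$.
By interpolation, $I_\omega$ has norm $O(|\omega|^{-3/2}\log|\omega|)$ from $H^{-1/2}$ to $L^2$.

The Fourier transform of a cutoff of $\Gamma_+^z$, as a function of $\Gamma$, is $O(|\omega|^{-\operatorname{Re}z-1})$.
Hence $uR_z$ is a norm convergent superposition of the $I_\omega$, holomorphic for $\operatorname{Re}z>-3/2$.
Cauchy's formula gives the bound for $\partial_zR_z$.
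\end{proof}

\subsection{Inverting the logarithm}
We let $L$ act componentwise on tensors.

\begin{prop}\label{prop:L}
Let $\LL=cL+c_1$ with constants $c\neq0$ and $c_1$.
Fix $s$ and write $|\cdot|=|\cdot|_{s,\Lambda}$.
For all sufficiently large $\nu$ the following holds on $\FF_T$:
\begin{enumerate}[(a)]
\item $|\partial^{\le1}f|\lesssim\nu^{-1}|\Box f|$ and $|\partial^{\le2}f|\lesssim\nu^{-1}|\partial^{\le1}\Box f|$.
\item Operators in $\Aa_0$ have norm $O(\nu^{-1})$.
\item $\LL$ is bijective. For $A\in\Aa$, the operators $\LL^{-1}A$ and $A\LL^{-1}$ are uniformly bounded, and $|Af|\lesssim|\partial^{\le1}f|$.
\end{enumerate}
For $s\le2$ the same is true for the norm $|\cdot|_{s,1}$.
\end{prop}

\begin{proof}
Say that an operator has \emph{type $j$} if it equals $\int_0^1K_\tau\,d\tau$, where the kernel of $K_\tau$ is supported in $\{t-t'=\tau\}$ and $K_\tau$ has norm $\lesssim\tau^je^{-\nu\tau}$.
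Multiplying the kernel by a regular $u$ preserves the type.
Indeed, expand $u$ locally in a Fourier series in $(x,y)$.
The coefficients with frequencies of length $n$ are $O((1+n)^{-100}(1+n/\Lambda)^{-j})$ for all $j$, and the corresponding multiplication operators have norm $O((1+n/\Lambda)^s)$.

Write the scalar wave equation as a symmetric hyperbolic system $\partial_t+\mathcal K$ for $f$ and the components of $df$ in an orthonormal frame.
Let $\mathcal V_\tau$ be the semigroup on $\FF_T$ with generator $-(\partial_t+\mathcal K)$.
It propagates the data at time $t-\tau$ to time $t$.
We commute $\partial_\tau v=-(\partial_t+\mathcal K)v$ with derivatives and integrate by parts.
The commutators are bounded by $|v|$ because the coefficients are regular, and the boundary term at $t=T$ has the good sign.
Hence
\begin{equation}\label{eq:V}
|\mathcal V_\tau v|\le e^{(C_s-\nu)\tau}|v| .
\end{equation}
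If $G$ is the scalar retarded Green's operator, then $\partial^{\le1}G$ is obtained from $\int\mathcal V_\tau\,d\tau$ and has type $0$.
This proves (a); first-order terms and commutators are absorbed for large $\nu$.
By Duhamel's formula, the commutator of $\mathcal V_\tau$ with a fixed smooth function has norm $\lesssim\tau e^{-\nu\tau}$.
So $u\,\partial^{\le1}G$ has type $1$ if $[u]=0$.

The slice of $R_{-1}$ at $t-t'=\tau$ is $\tau$ times an average over $S^2$ of weighted pullbacks by regular diffeomorphisms, namely those which follow null geodesics for the time $\tau$.
Thus $R_{-1}$ has type $1$.
The leading scalar Hadamard coefficient $V_0$ satisfies $[V_0]=1$ and $\Box(V_0R_{-1})=\delta+(\Box V_0)R_{-1}$.
Therefore $V_0R_{-1}=G+G\circ((\Box V_0)R_{-1})$, and $\partial R_{-1}-\partial G$ has type $1$.
If $u=v\cdot\partial_x\Gamma$, then $uQ=4v\cdot\partial R_{-1}$ by \eqref{eq:Q}.
This has type $0$, which proves (b).

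For $u=t-t'$ we have $[v]=-\frac12\operatorname{grad}t$.
Up to type $1$, the slices of $(t-t')Q$ are therefore $2P_\tau$, where $P_\tau$ is the diagonal entry of $\mathcal V_\tau$ belonging to the normal derivative.
Let $\chi$ be a cutoff function equal to $1$ near $0$.
In normal coordinates about $x$, the distribution $Q(x,\cdot)$ is that of Minkowski space.
It is homogeneous of degree $-4$ up to a logarithmic multiple of $\delta$.
Rescaling shows that $\chi((t-t')/\eps)Q$, applied to $f$, equals $(a\log\eps+b)f+o(1)$ with regular functions $a,b$.
Add $(1-\chi((t-t')/\eps))Q$ and let $\eps\to0$.
The logarithms cancel because the sum does not depend on $\eps$, and we obtain
\begin{equation}\label{eq:L}
L=2\int_0^1(1-P_\tau)\,\frac{d\tau}\tau+B
\end{equation}
with $B$ uniformly bounded.
Since $|(1-P_\tau)f|\lesssim\tau|\partial^{\le1}f|$, the integral converges and $|Lf|\lesssim|\partial^{\le1}f|$.
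By \eqref{eq:V},
$$
\operatorname{Re}\langle f,(L+c_1/c)f\rangle\ge\Big(2\int_0^1\big(1-e^{(C_s-\nu)\tau}\big)\frac{d\tau}\tau-O(1)\Big)|f|^2
\ge(2\log\nu-O(1))\,|f|^2 .
$$
The same bound holds if the integral in \eqref{eq:L} starts at $\eps<1/\nu$.
These truncated operators are bounded and coercive, hence invertible on the completion of $\FF_T$.
A weak limit gives a solution of $\LL f=F$ in each $H^s$, $s\ge1$.
The solutions agree by the estimate for $s=0$, since different $\nu$ give equivalent norms.
So $\LL$ is bijective on $\FF_T$, and $\LL^{-1}$ and $\LL^{-1}L$ are uniformly bounded.
Finally, $uQ$ differs from $Q\circ[u]$ and from $[u]\circ Q$ by elements of $\Aa_0$.
This proves (c).

For $s\le2$ the argument only uses $C^{100}$-bounds on the coefficients, so it also applies to $|\cdot|_{s,1}$.
\end{proof}

\section{The stress tensor as a function of the metric}\label{sec:stress}

\subsection{Bounds}

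\begin{prop}\label{prop:tame}
Let $g$ depend smoothly on finitely many parameters and be $\Lambda$-regular, where derivatives with respect to the parameters count like all others.
Then $\TT$ and $[W^+]$ are smooth, and their derivatives of order $j$ are $O(\Lambda^{j+r})$.
Near the diagonal, $W^\pm$ and $G_{\ret/\adv}-G^0_{\ret/\adv}$ are bounded in $C^N$, uniformly in $\Lambda$.
\end{prop}

\begin{proof}
The equal-time restriction of $S^+$ solves a symmetric hyperbolic system $\mathcal S$ on $\R\times\Sigma\times\Sigma$, obtained by adding the Dirac equations in the two variables.
Fix $j$.
Let $H_\Lambda$ be the equal-time restriction of $H^+$, with sufficiently many terms for this $j$, with $\log\sigma$ replaced by $\log(\Lambda^2\sigma)$, and cut off at distance comparable to $1/\Lambda$ from the diagonal.

After multiplying coordinates and parameters by $\Lambda$, the metric $\Lambda^2g$ has uniformly bounded derivatives of all orders.
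The errors $DH^+$ and $H^+D$ have the form $a\sigma_+^{-3}+b\log\sigma_+$ with $a,b$ bounded in $C^\infty$ in these coordinates.
By (F2) they are as smooth as we wish, so $a$ and $b$ are divisible by a high power of $\sigma$.
In normal coordinates $\sigma$ is a fixed quadratic form, and division by it is continuous in $C^\infty$.
Hence $\mathcal SH_\Lambda$ is uniformly bounded in $C^{j+5}$ in the rescaled picture.
In the original coordinates its derivatives of order $k\le j+5$ are $O(\Lambda^{k+4})$.

The same bound holds for $w=S^+-H_\Lambda$ at $t=0$.
For the metric $g_0$ this follows from (F2) by changing the cutoff and the logarithm.
Passing from $g_0$ to $g$ changes $H_\Lambda$ at $t=0$ by a smooth kernel, because the Taylor series agree, and this kernel is uniformly bounded in the rescaled picture.

Now apply the energy estimate to $\mathcal Sw=-\mathcal SH_\Lambda$, weighting derivatives of order $k$ by $\Lambda^{-k}$.
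Its constants are uniform because the coefficients are regular.
By Sobolev embedding, the derivatives of $w$ of order $k\le j+1$ are $O(\Lambda^{k+8})$.
By the Dirac equation, $\TT$ and $[W^+]$ are given by the $1$-jet of $w$ on the diagonal, up to local terms and local terms times $\log\Lambda$.
This proves the first claim.

For a fixed number of derivatives, the argument with $\Lambda=1$ involves only finitely many derivatives of $g$, hence at most $r_0$.
Solving the Dirac equation in the first variable extends the bound from equal times to a neighborhood of the diagonal.
The kernels $G_{\ret/\adv}-G^0_{\ret/\adv}$ are bounded by the energy estimate for $D$ in the same way.
\end{proof}

Let $\EE$ be the linearization of $E$ at a $\Lambda$-regular metric $g$.
It is a causal operator on $\FF_T$.
A field $h$ of frequency $\mu\ge\Lambda$ and sufficiently small size $\sim\mu^{-r_0-3}$ gives a $\mu$-regular family $g+ah$, $|a|\le1$, with larger $K_j$.
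So $\EE$ is tame.
Using two parameters and summing over the pieces $h_\mu$, we get
\begin{equation}\label{eq:Taylor}
\|\EE h\|_0\lesssim\Lambda^r\|h\|_r,\qquad
\|E(g+h)-E(g)-\EE h\|_0\lesssim\Lambda^r\|h\|_r^2 ,
\end{equation}
the latter if $g+h$ is $\Lambda$-regular as well.
Covariance and the identity $\dv E=0$ give
\begin{equation}\label{eq:Ward}
\EE(\mathcal L_Yg)=\mathcal L_YE(g),\qquad \|\dv\EE h\|_1\lesssim\|E(g)\|_{C^2}\|h\|_2
\end{equation}
for vector fields $Y\in\FF_T$.
Here and below $E(g)$ is regarded as an element of $\FF_T$.
This is possible because $E(g)$ is smooth and equals $E(g_0)$ for $t<0$, so it vanishes to infinite order along $\Sigma$.

\subsection{Local terms}
Consider operators $\mathcal P_{g,m}$ between tensors of even rank which are defined near the diagonal for all $g$ and $m$.
We call them \emph{natural} if the following holds.
They are covariant under local isometries.
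The value $\mathcal P_{g,m}h(x)$ is a distribution in $h$ and is $C^5$ in any parameters on which $(g,m)$ depends smoothly.
Under $(g,m)\mapsto(\eps^{-2}g,\eps m)$ they scale like an operator of fourth order, up to a polynomial in $\log\eps$.

\begin{lemma}\label{lem:natural}
A natural operator with kernel supported on the diagonal is a fixed Lorentz invariant contraction of $\nabla^4h$ plus a differential operator of order at most $2$ whose coefficients are polynomial in $m$, the curvature, and its derivatives.
\end{lemma}

\begin{proof}
In normal coordinates write $\mathcal Ph(0)=\sum_kq_k(g,m)\,\partial^kh(0)$, and let $g_\eps$ have the components $g_{ab}(\eps x)$.
Then $q_k(g_\eps,\eps m)$ is $\eps^{4-k}$ times a polynomial in $\log\eps$, and it is $C^5$ at $\eps=0$.
Hence $q_k=0$ for $k>4$, and $q_k(g,m)$ is the Taylor coefficient of order $4-k$ otherwise.
Regarding the Taylor coefficients of $g$ as independent parameters, we see that $q_k$ is a polynomial of weight $4-k$ in them and in $m$.
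Since $g$ has no linear term, $q_3$ is $m$ times an invariant tensor of odd rank, and therefore zero.
\end{proof}

\subsection{The linearization}

\begin{prop}\label{prop:structure}
There are constants $c\neq0$ and $c_1$ such that, for every $\Lambda$-regular metric,
\begin{align}
\EE h&=c_1\Box^2h+(uQ_4)h+\NN\Theta^*h+\RR h+\ns Zh,\label{eq:S1}\\
\tr\EE h&=(3\alpha\Box+A_1)\Theta^*h+(u_1Q_3)h+\RR_1h,\label{eq:S2}
\end{align}
where
$$
\NN=\big(\alpha-\tfrac{c_1}3\big)g_{ab}\Box+k\,\sigma_{ab}\,Q_3 .
$$
Here $u$, $u_1$ and the scalar $k$ are regular, $[u]=-c\cdot\mathrm{id}$, $[k]=c/3$, and $A_1\in\Aa$.
The operators $\RR$ and $\RR_1$ are remainders, and $Z$ is a linear operator on $\FF_T$.
\end{prop}

\begin{proof}
We write $\equiv$ for equality modulo terms of the form $\ns(\,\cdot\,)$ in the variable $x$.
The terms with $\kappa$ and $\lambda$ contribute a differential operator of second order, so we omit them.

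\emph{Step 1. Splitting.}
The variation of $S^+$ solves the linearized Dirac equation in both variables and vanishes if $t,t'\le0$.
Hence it equals $-G_\ret\dot DS^+-S^+\dot DG_\adv$, and
\begin{align*}
-\dot W^+={}&\big(G^0_\ret\dot DH^++H^+\dot DG^0_\adv+\dot H^+\big)+\big(G_\ret\dot DW^++W^+\dot DG_\adv\big)\\
&+\big((G_\ret-G^0_\ret)\dot DH^++H^+\dot D(G_\adv-G^0_\adv)\big).
\end{align*}
The left-hand side and the last two brackets are $C^1$ near the diagonal, hence so is the first bracket.
Inserting this in \eqref{eq:T} gives $\EE=\EE^\loc+\EE^\reg$.
Here $\EE^\loc$ consists of the first bracket and the variations of all curvature terms.
The part $\EE^\reg$ consists of the other brackets and the variation of the operator in front of $W^+$.

The operator $\EE^\loc$ does not depend on the state and is natural.
For the dependence on parameters, place the metrics in a spacetime $\R\times T^3$ which is flat in the past and apply Proposition~\ref{prop:tame} to $\EE-\EE^\reg$.

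\emph{Step 2. The regular part.}
The kernels $G_{\ret/\adv}-G^0_{\ret/\adv}$ are $C^N$ and vanish outside the light cone.
So the third bracket contributes a bounded kernel.
The variation of the operator in \eqref{eq:T} is of first order in $h$, with bounded coefficients.

The second bracket contributes products of derivatives of $W^+$ and of a retarded Green's operator $G$ of $D$ or of its dual.
Each product contains the two derivatives $\nabla_b$ and $\nabla_{d'}$.
The operator $G$ is bounded on Sobolev spaces, and multiplication of kernels by $C^{N-2}$-functions preserves bounds in low Sobolev norms, by Fourier expansion.
Thus all terms are bounded from $H^1$ to $L^2$, except those of the form $W^+\cdot\nabla_b\nabla_{d'}G$.
Up to terms of the former kind, these equal $\ns Z[W^+]$, where $Z[w]$ has a kernel of the form $w\cdot\nabla_{d'}G$.

Since $W^+$ has limited regularity, we replace $Z[W^+]$ by a paraproduct \cite{Bo}.
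Let $W_\mu$ be a mollification of $W^+$ at scale $1/\mu$ with $\|W^+-W_\mu\|_{C^{N-2}}\lesssim\mu^{-2}$.
Put $Z^\flat h=\sum_\mu Z[W_\mu]h_\mu$.
Then
$$
\|Z[W^+]h-Z^\flat h\|_1\lesssim\sum_\mu\mu^{-2}\|h_\mu\|_2\lesssim\|h\|_1 .
$$
Moreover, $Z^\flat$ is causal and tame.
Indeed, if $h$ has frequency $\mu'$ and size $1$, then $Z[W_\mu]h_\mu$ has frequency $\mu$ and size $\mu^r\min(1,(\mu'/\mu)^j)$ for every $j$.
We have shown that $\EE^\reg-\ns Z^\flat$ is bounded from $H^1$ to $L^2$.

\emph{Step 3. The local part off the diagonal.}
If $h$ is supported at times before $x$, the first bracket equals $H^+\dot DH^--H^-\dot DH^+$ near $(x,x)$.
The product of $H^\pm(x,y)$ and $H^\mp(y,x)$ is a product of boundary values from the same side.
Off the diagonal, the kernel of $\EE^\loc$ is therefore a nonzero multiple of the difference of the two boundary values, on the past cone, of
\begin{equation}\label{eq:Phi}
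\begin{split}
\Phi=\tr\big(&\gamma_a\nabla_b\nabla_{d'}H_1\,\gamma_{c'}H_2+\gamma_aH_1\,\gamma_{c'}\nabla_b\nabla_{d'}H_2\\
&-\gamma_a\nabla_bH_1\,\gamma_{c'}\nabla_{d'}H_2-\gamma_a\nabla_{d'}H_1\,\gamma_{c'}\nabla_bH_2\big).
\end{split}
\end{equation}
Here $H_1=H(x,y)$ and $H_2=H(y,x)$ are the expressions in (F2) without the $i0$.
Symmetrization in $ab$ and in $c'd'$ is understood.

Write $H_i=M_i\sigma^{-2}+M_i'\sigma^{-1}+M_i''\log\sigma$, where $M_1=\gamma^e\sigma_eU$ and $M_2(x,y)=M_1(y,x)$.
The Clifford relations give
$$
\tr(\gamma_aM_1\gamma_{c'}M_2)=f\,\sigma_a\sigma_{c'}+\sigma\cdot(\text{smooth}),\qquad [f]\neq0 .
$$
In the contribution of the two double poles to \eqref{eq:Phi}, the terms in which exactly one derivative falls on a factor $\sigma^{-2}$ cancel.
What is left is
$$
\sigma^{-4}\big(\text{smooth}-4\,(\nabla_b\nabla_{d'}\log\sigma)\tr(\gamma_aM_1\gamma_{c'}M_2)\big).
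$$
A double and a simple pole give a pole of order $5$ only if both derivatives fall on powers of $\sigma$, and then there is a factor $\sigma_b$.
All other poles have order at most $4$.
Thus
\begin{equation}\label{eq:Phi2}
\Phi=4f\,\sigma_a\sigma_b\sigma_{c'}\sigma_{d'}\,\sigma^{-6}+\sigma_{(a}v_{b)c'd'}\,\sigma^{-5}+u'\sigma^{-4}+\Phi_{\log}
\end{equation}
with regular $v$ and $u'$.

The last term is a regular combination of $\log\sigma\cdot\nabla^j\sigma^{-1}$ and $\log\sigma\cdot\nabla^j\log\sigma$ with $j\le3$.
If $j=3$, one of the derivatives is $\nabla_b$.
Up to poles of order at most $4$, these expressions equal $\nabla^j(\sigma^{-1}\log\sigma)$ and $\frac12\nabla^j\log^2\sigma$.
Modulo $\ns$ we may move $\nabla_b$ to the coefficient and assume $j\le2$.
The jumps of $\sigma^{-1}\log\sigma$ and $\log^2\sigma$ are combinations of $R_z$ and $\partial_zR_z$ at $z=-1,0$.
So $\Phi_{\log}$ contributes operators of the kind in Lemma~\ref{lem:half}.

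Next we use $\sigma_a\sigma^{-j-1}=-\frac1j\nabla_a\sigma^{-j}$.
Modulo $\ns$, the second term of \eqref{eq:Phi2} can thus be absorbed into the third.
Let $\Theta_y$ denote $\Theta$ acting in $y$.
Up to terms of these two kinds and modulo $\ns$, the first term equals
$$
\tfrac15\,\Theta_y\big(f\sigma_a\sigma_b\,\sigma^{-4}\big),\qquad\text{and this in turn equals}\qquad
\tfrac1{15}\,\Theta_y\big(f\sigma_{ab}\,\sigma^{-3}\big).
$$
Applying $\Theta_y$ to a kernel means composing the operator with $\Theta^*$.
We extend the jump of $\sigma^{-j}$ to the diagonal by the corresponding multiple of $Q_j$, also in the terms under $\ns$.
Then, off the diagonal,
\begin{equation}\label{eq:off}
\EE^\loc=uQ_4+(k\sigma_{ab}Q_3)\Theta^*+\RR'+\ns Z' .
\end{equation}
Here $[k]\neq0$, the operators $\RR'$ and $Z'$ are tame, and $\RR'$ is bounded from $H^{3/2}$ to $L^2$.

\emph{Step 4. The diagonal.}
All operations in Step~3 are covariant and respect scaling.
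Hence Lemma~\ref{lem:natural} applies to the difference of the two sides of \eqref{eq:off}.
Modulo $\ns$ and terms of second order, the invariant contractions of $\nabla^4h$ are spanned by $\Box^2h$, $g\Box^2\tr h$, and $g\Box\Theta^*h$.
Likewise, $[k]$ is a universal constant and $[u]$ is a universal combination of $\mathrm{id}$ and $g\tr$.

To find the constants, take the vacuum on Minkowski space with $m=0$, where $\EE=\EE^\loc$.
We have shown that
$$
\EE h\equiv f_1\Box^2h+f_2\,g\Box^2\tr h+f_3\,g\Box\Theta^*h,
$$
where the $f_i$ are affine functions of $L$ and $f_3$ is not constant.
Take the Fourier--Laplace transform at a non-null covector $p$.
Since $\dv\EE h=0$, the tensor $\EE h$ lives on $p^\perp$, and there the terms $\ns(\,\cdot\,)$ vanish.
Gauge invariance, applied to $h=p\otimes p$, gives $f_2=0$.
By \eqref{eq:anomaly} we have $\tr\EE h=3\alpha\Box\Theta^*h$, and this gives $f_1+3f_3=3\alpha$.
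So $f_1=cL+c_1$ with $c\neq0$, and $f_3=\alpha-f_1/3$.

This proves \eqref{eq:S1} with a tame $Z$.
The operator $\RR$ is the sum of a second-order differential operator with regular coefficients and a causal operator bounded from $H^{3/2}$ to $L^2$.
The latter is tame because $\EE$ and all other terms are.
By Lemma~\ref{lem:rem}, $\RR$ is a remainder.

\emph{Step 5. The trace.}
By \eqref{eq:anomaly}, $\tr\EE h$ is the sum of $3\alpha\Box\Theta^*h$, a remainder, and a multiple of the variation of $m\tr[W^+]$.
We treat this variation as above, with the identity in place of $\gamma_a(\nabla_b-\nabla_{b'})$.
As there is one derivative less, the regular part is bounded from $H^1$ to $L^2$, and the logarithmic terms have $j\le2$.
The analog of $\Phi$ is $m\tr(\nabla_{d'}H_1\gamma_{c'}H_2-H_1\gamma_{c'}\nabla_{d'}H_2)$.
The trace vanishes on endomorphisms which reverse chirality.
Hence one of the $H_i$ contributes only its even part $m(U\sigma^{-1}+V\log\sigma)$.
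The only pole of order greater than $3$ is then a scalar multiple of $\sigma_{c'}\sigma_{d'}\sigma^{-4}$.
Up to poles of order $3$ it has the form $\Theta_y(f'\sigma^{-2})$.
This gives the terms $A_1\Theta^*$ and $u_1Q_3$.
The terms on the diagonal have order at most $2$ by Lemma~\ref{lem:natural}, since everything vanishes for $m=0$.
Lemma~\ref{lem:rem} completes the proof of \eqref{eq:S2}.
\end{proof}

\begin{lemma}\label{lem:transpose}
The transpose $\EE^t$ has a representation \eqref{eq:S1}, \eqref{eq:S2} with the time orientation reversed.
\end{lemma}

\begin{proof}
Let $\EE_\adv$ be the linearization of $E$ with the state held fixed in the future of $h$.
It has such a representation, since nothing above depends on the choice of time orientation.
Off the diagonal, the kernel of $\EE$ is formed from $S^+\dot DS^--S^-\dot DS^+$ for $t'<t$.
That of $\EE_\adv$ is formed from the negative of this expression for $t'>t$.
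By cyclicity of the trace in \eqref{eq:Phi}, exchanging $x$ and $y$ exchanges the two products.
So $\EE^t-\EE_\adv$ is a differential operator, and for the same reason so is $(\EE^\loc)^t-\EE_\adv^\loc$.

The latter is natural.
It vanishes on Minkowski space for $m=0$, because the symbol found in Step~4 is symmetric and the reflection $x\mapsto-x$ exchanges the retarded and the advanced problem.
By Lemma~\ref{lem:natural} it has order at most $2$.
The regular parts and their transposes are bounded from $H^2$ to $L^2$ by the description in Step~2.
Hence $\EE^t-\EE_\adv$ has order at most $2$.
Its coefficients are smooth, so for a fixed metric it is a remainder.
\end{proof}

We will use this lemma only for a fixed metric, with $\Lambda=1$.

\section{The linearized equation}\label{sec:linear}

The next proposition uses only \eqref{eq:S1} and \eqref{eq:S2}, and no estimate for $Z$.

\begin{prop}\label{prop:linear}
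For every symmetric tensor $F\in\FF_T$ there is $h\in\FF_T$ with
\begin{equation}\label{eq:hbound}
\|h\|_2\lesssim\|F\|_0,\qquad \|h\|_s\lesssim\|F\|_s+\Lambda^{s+2}\|F\|_0\quad\text{for all }s,
\end{equation}
such that
\begin{equation}\label{eq:residual}
\|\EE h-F\|_0\lesssim\|\dv(\EE h-F)\|_1 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. A reduced system.}
We drop $\ns Zh$ and replace $\Theta^*h$ by an independent function $\rho$:
\begin{equation}\label{eq:reduced}
\begin{aligned}
c_1\Box^2h+(uQ_4)h+\NN\rho+\RR h&=F,\\
(3\alpha\Box+A_1)\rho+(u_1Q_3)h+\RR_1h&=\tr F .
\end{aligned}
\end{equation}
Take $v=\Box^2h$ and $w=\Box\rho$ as unknowns.
For $s\ge1$ use the norm $|\cdot|=|\cdot|_{s,\Lambda'}$ with $\Lambda'=\Lambda^{1+2/s}$, and for $s=0$ use $|\cdot|_{0,1}$.
The metric is also $\Lambda'$-regular, and \eqref{eq:rem} gives $|\RR h|+|\RR_1h|\lesssim|\partial^{\le2}h|$.
By Proposition~\ref{prop:L}~(a),
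$$
|\partial^{\le2}h|+|\partial^{\le1}\Box h|+|\partial^{\le1}\rho|\lesssim\nu^{-1}(|v|+|w|).
$$
By Lemma~\ref{lem:algebra},
$$
c_1\Box^2+uQ_4\in(\LL+\Aa_0)\Box^2+\Aa\,\partial^{\le1}\Box+\Aa\,\partial^{\le2},
\qquad \NN,\ u_1Q_3\in\Aa\,\Box+\Aa\,\partial^{\le1}.
$$
Apply $\LL^{-1}$ to the first equation.
By Proposition~\ref{prop:L}~(b) and (c), the system becomes
$$
v+Bw+O(\nu^{-1})(v,w)=\LL^{-1}F,\qquad 3\alpha w+O(\nu^{-1})(v,w)=\tr F,
$$
where $B$ is uniformly bounded.
Since $\alpha\neq0$, this is a small perturbation of an invertible triangular system.
The Neumann series does not depend on $s$ and converges in each norm for $\nu=\nu(s)$ large.
This gives a smooth solution with \eqref{eq:hbound}.

\emph{Step 2. The residual.}
Put $\zeta=\Theta^*h-\rho$, $\Omega=\EE h-F$, and $q=\dv\Omega$.
Subtracting \eqref{eq:reduced} from \eqref{eq:S1} and \eqref{eq:S2} gives
\begin{equation}\label{eq:Omega}
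\Omega=\alpha\Theta\zeta+g\,\eta+K\zeta+\ns Y,\qquad \tr\Omega=3\alpha\Box\zeta+A_1\zeta,
\end{equation}
where
$$
\eta=-\tfrac{c_1}3\Box\zeta+(kQ_3)\zeta,\qquad K=k(\sigma_{ab}-g_{ab})Q_3,\qquad Y=Zh-\alpha\,d\zeta .
$$
From now on write $|\cdot|_s=|\cdot|_{s,1}$ and put $M=|\LL\zeta|_2$.
Then $|A\zeta|_2\lesssim M$ for all $A\in\Aa$.
By Lemma~\ref{lem:algebra}~(a) we have $\eta\in-\frac13\Box(\LL+\Aa_0)\zeta+\partial^{\le1}\Aa\zeta$.
Proposition~\ref{prop:L} gives $M\lesssim\nu^{-1}(|\eta|_1+M)$, hence
\begin{equation}\label{eq:M}
M\lesssim\nu^{-1}|\eta|_1 .
\end{equation}

The crucial point is that the divergence of $K$ is no more singular than $K$.
Indeed, $(\sigma_{ab}-g_{ab})\sigma^a=0$ implies $(\sigma_{ab}-g_{ab})\nabla^aR_z=0$ for all $z$.
Therefore
$$
\dv\circ K=\nabla^a\big(k(\sigma_{ab}-g_{ab})\big)\,Q_3 ,
$$
and this coefficient vanishes on the diagonal.
Put $\omega=q-\alpha\Ric(\nabla\zeta)-\dv K\zeta$.
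By Lemma~\ref{lem:algebra}~(c),
$$
|K\zeta|_1\lesssim M,\qquad |\omega|_1\lesssim|q|_1+M .
$$
Let $f=\dv Y$.
We take the trace, the divergence, and the double divergence of \eqref{eq:Omega}.
With \eqref{eq:ident} this yields
\begin{align*}
3\eta&=-(\eta+f)-\tr K\zeta+A_1\zeta,\\
\Box Y-\Ric(Y)&=2\,d\eta+df-2\omega,\\
\Box(\eta+f)&=\dv(\Ric(Y)-\omega).
\end{align*}
Consequently,
$$
|\eta|_1+|f|_1\lesssim|\eta+f|_1+M,\qquad
|Y|_1+|\eta+f|_1\lesssim\nu^{-1}\big(|\eta|_1+|f|_1+|Y|_1+|\omega|_1\big).
$$
For large $\nu$, these estimates and \eqref{eq:M} imply $M+|\eta|_1+|Y|_1\lesssim|q|_1$.
Inserting this in \eqref{eq:Omega} proves \eqref{eq:residual}.
\end{proof}

\section{The existence and uniqueness theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\alpha\neq0$ and $m\ge0$.
Every Cauchy datum has a development on $[-T,T]\times\Sigma$ for some $T>0$.
Any two developments agree where both are defined.
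\end{theorem}

\begin{proof}
It suffices to consider $t\ge0$.
The past is treated by reversing the time orientation, and the two parts fit together smoothly because their Taylor series agree.

\emph{Existence.}
We use a Nash--Moser iteration, compare \cite{Ha}.
Let $g$ be Gaussian and $\Lambda$-regular with $e=\|E(g)\|_0\le1$.
Apply Proposition~\ref{prop:linear} to $F=-E(g)$.
By Proposition~\ref{prop:tame} and \eqref{eq:hbound}, $\|F\|_s+\|h\|_s\lesssim\Lambda^{s+r}$ for all $s$.
Interpolating between $H^0$ and $H^{8j}$ we get
\begin{equation}\label{eq:hj}
\|F\|_j+\|h\|_j\lesssim e^{7/8}\Lambda^{j+r}\qquad\text{for all }j.
\end{equation}
Since $\dv F=0$, \eqref{eq:Ward} and \eqref{eq:residual} give $\|\EE h+E(g)\|_0\lesssim\Lambda^re^{7/4}$.
We may replace $h$ by its real part.
Integrating ordinary differential equations in $t$, we find $Y\in\FF_T$ such that $h'=h+\mathcal L_Yg$ satisfies $h'(\partial_t,\cdot)=0$.
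By \eqref{eq:Ward}, both estimates also hold for $h'$.

Put $\Lambda_+=\Lambda^{3/2}$ and $g_+=g+J_{\Lambda_+}h'$.
By \eqref{eq:J} and \eqref{eq:hj}, any fixed norm of $h'-J_{\Lambda_+}h'$ is $O(\Lambda^{-l})$ for every $l$.
If $g_+$ is $\Lambda_+$-regular, then \eqref{eq:Taylor} yields
\begin{equation}\label{eq:step}
\|E(g_+)\|_0\le C\Lambda^re^{7/4}+C_l\Lambda^{-l}\qquad\text{for all }l.
\end{equation}
We now fix $r$.

Choose the constants $K_j$ such that $\|J_\mu f\|_{C^{r_0+j}}\le K_j\mu^{r_0+3+j}\|f\|_0$, including the extension beyond $t=T$.
Choose $n$ so large that
$$
n/4\ge r+1,\qquad 7n/8\ge r+1+\tfrac32(r_0+4).
$$
Next choose $\Lambda_0$ large.
Since $E(g_0)$ vanishes to infinite order along $\Sigma$, we can then choose $T$ so small that $\|E(g_0)\|_0\le\Lambda_0^{-n}$.
Recall that no constant depends on $T$.

Iterate the above step, starting from $g_0$, with $\Lambda_{i+1}=\Lambda_i^{3/2}$.
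Suppose that $g_i$ is $\Lambda_i$-regular and $e_i=\|E(g_i)\|_0\le\Lambda_i^{-n}$ up to some index.
Then $\|h_i'\|_0\le\Lambda_{i+1}^{-r_0-4}$, and hence $\|g_{i+1}-g_i\|_{C^{r_0+j}}\le K_j\Lambda_{i+1}^{j-1}$.
As $\sum\Lambda_i^{-1}$ is small, $g_{i+1}$ is $\Lambda_{i+1}$-regular.
By \eqref{eq:step}, $e_{i+1}\le\Lambda_{i+1}^{-n}$.
So the iteration continues indefinitely.

If $e_i=O(\Lambda_i^{-p})$ for some $p\ge n$, then \eqref{eq:step} gives $e_i=O(\Lambda_i^{-p-2/3})$.
Thus $e_i$ decays faster than any power of $\Lambda_i$.
By \eqref{eq:hj}, the $g_i$ converge in $C^\infty(X_T)$ to a Gaussian metric $g$ which equals $g_0$ for $t\le0$.
By \eqref{eq:Taylor}, $E(g)=0$.

\emph{Uniqueness.}
Let $g$ and $g+h$ be developments.
Moving $\Sigma$ to the last time up to which they agree, it suffices to show that $h=0$ on $X_T$ for small $T$.
We linearize at $g$ and take $\Lambda=1$.
By \eqref{eq:Taylor}, $\|\EE h\|_0\lesssim\|h\|_r^2$.

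Let $f$ be a smooth spatial symmetric tensor which vanishes for $t\ge T$.
The equation $\dv F=0$ is a system of ordinary differential equations in $t$ for $F^{0j}$ and $F^{00}$.
Solving it backwards, we obtain a divergence free $F$ with spatial part $f$ which vanishes for $t\ge T$ and satisfies $\|F\|_0\lesssim\|f\|_2$ on $[0,T]\times\Sigma$.

Since $E(g)=0$, \eqref{eq:Ward} shows that $\dv\circ\,\EE^t=0$.
By Lemma~\ref{lem:transpose} and Proposition~\ref{prop:linear}, there is $\tilde h$, vanishing for $t\ge T$, with $\EE^t\tilde h=F$ and $\|\tilde h\|_0\lesssim\|f\|_2$.
As $h$ is spatial,
$$
|\langle h,f\rangle|=|\langle h,F\rangle|=|\langle\EE h,\tilde h\rangle|\lesssim\|h\|_r^2\,\|f\|_2 .
$$
By duality and interpolation on $X_T$,
$$
\|h\|_{-2}\lesssim\|h\|_r^2\lesssim\|h\|_{-2}\,\|h\|_{2r+2},
$$
uniformly in $T$.
Since $\|h\|_{2r+2}\to0$ as $T\to0$, we conclude that $h=0$ for small $T$.
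\end{proof}

\begin{remark}
A solution of \eqref{eq:SCE} which is smooth up to a compact spacelike boundary, and whose state is Hadamard up to this boundary, induces a Cauchy datum on it.
Hence it can be continued, uniquely in Gaussian coordinates.
For $m=0$ the local index theorem \cite[Thm.~5.6]{BS} describes the chiral current on these spacetimes, now with a geometry that is generated by the quantum field itself.
\end{remark}

\appendix

\section{Construction of Cauchy data}

Let $m=0$.
Then $\tr E$ does not depend on the state, so $\tr E=0$ is a differential equation for the metric.
Write $g_t=e^{\psi}\hat g_t$.
Then $\tr E$ is $9\alpha\,\partial_t^4\psi$ plus terms with fewer $t$-derivatives of $\psi$.
For arbitrary $\hat g_t$ and arbitrary $\psi,\dots,\partial_t^3\psi$ on $\Sigma$, the trace equation can therefore be solved to infinite order along $\Sigma$.
We show that, near the Einstein static universe, this is the only restriction on the metric.

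\subsection{Prescribing the Taylor series of the stress tensor}
Adding a selfadjoint smoothing operator $\phi$ to $C$ changes $\TT$ by a traceless, divergence free tensor $\TT(\phi)$.

\begin{lemma}\label{lem:jets}
Let $F$ be real, and traceless and divergence free to infinite order along $\Sigma$.
Then $F$ has the Taylor series of some $\TT(\phi)$.
If $F$ ranges over a bounded subset of $C^\infty$ and the metric over a compact smooth family, then the kernels $\phi$ can be chosen in a bounded subset of $C^\infty$.
\end{lemma}

\begin{proof}
The Taylor series of $F$ is determined by $F_{ij}$ and $F_{0i}$ on $\Sigma$ and by the tracefree parts of $\partial_t^kF_{ij}$, $k\ge1$.
Let $a(\xi)$ be the principal symbol of the Dirac Hamiltonian.
Suppose that $\phi(x,y)=O(|x-y|^{k+1})$.
Its leading Taylor term at a point is an arbitrary real linear functional $\ell$ on the homogeneous polynomials of degree $k+1$ in $\xi$ with Hermitian matrix values.
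By the Dirac equation, $\TT(\phi)=O(t^k)$, and $f^{ij}\partial_t^k\TT_{ij}(\phi)$ is a nonzero multiple of
$$
\ell\big((i\ad a(\xi))^k\,a(f\xi)\big)
$$
for symmetric $f$.
For $k=0$, moreover, $v^i\TT_{0i}(\phi)$ is a nonzero multiple of $\ell(\xi(v)\cdot\mathrm{id})$.

The map $(f,v)\mapsto a(f\xi)+\xi(v)\cdot\mathrm{id}$ is injective.
For $k\ge1$ the displayed polynomial vanishes only if $f\xi$ is parallel to $\xi$ for all $\xi$, that is, if $f$ is a multiple of the identity.
Hence the data of order $k$ can be prescribed without affecting those of lower order.
Induction and Borel's lemma finish the proof.
The cutoffs in Borel's lemma can be chosen uniformly on bounded sets.
\end{proof}

\subsection{Deformations of the static universe}
Let $g^0$ be the product metric on $\R\times S^3$ with a round sphere.
Let $D_\Sigma$ be the Dirac Hamiltonian and $P$ its positive spectral projection.
For a rapidly decreasing function $n$ with $0\le n\le\frac12$ put $b=n(|D_\Sigma|)$.
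Then $P-PbP+P^\perp bP^\perp$ is an invariant Hadamard state.
Its stress tensor depends on $n$ only through the energy $\operatorname{Tr}(b|D_\Sigma|)$.
Let $n_0$ be a Fermi distribution, and suppose that the corresponding thermal state and $g^0$ solve \eqref{eq:SCE}.
For given $\alpha$, $\beta$, radius, and temperature, this holds for exactly one pair $(\kappa,\lambda)$, because $\Ein$ and $g^0$ form a basis of the invariant symmetric tensors.

\begin{prop}
Let $g^\eps$ be a smooth curve of Gaussian metrics through $g^0$ which satisfy $\tr E=0$ to infinite order along $\Sigma$.
For all small $\eps$ there is a state $C^\eps$ such that $(g^\eps,C^\eps)$ is a Cauchy datum.
\end{prop}

\begin{proof}
Deform $g^\eps$ to $g^0$ in the past and evolve $P$.
This gives Hadamard states $P_\eps$ which form a smooth family of pseudodifferential projections \cite{GS}, with $P_0=P$.
Put
$$
C_{\eps,n}=P_\eps-P_\eps bP_\eps+P_\eps^\perp bP_\eps^\perp .
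$$
Both $C_{\eps,n}$ and $1-C_{\eps,n}$ are bounded below by $P_\eps bP_\eps+P_\eps^\perp bP_\eps^\perp\ge b/2$.

Let $(\chi_j)$ be a dyadic partition of unity.
Consider all rapidly decreasing $n\le\frac12$ of the form $\vartheta n_0+\sum_j\vartheta_j2^{-10j}\chi_j$, with $\vartheta,\vartheta_j\in[0,1]$, which have the same energy as $n_0$.
The corresponding $b$ form a bounded set of pseudodifferential operators of order $-10$.
On the range of the evolved $P_\eps$, and on its complement, the Hamiltonian agrees with an operator with scalar principal symbol.
By Egorov's theorem, the time evolution of $C_{\eps,n}-P_\eps$ is bounded in order $-10$, together with all derivatives in $t$ and $\eps$.
Since $E(g^0,C_{0,n})=0$, the tensors $\eps^{-1}E(g^\eps,C_{\eps,n})$ form a bounded subset of $C^\infty$ as $\eps$ and $n$ vary.

By Lemma~\ref{lem:jets} they agree to infinite order with $\TT(\phi_{\eps,n})$ for a bounded set of smooth kernels $\phi_{\eps,n}$.
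By Schur's test in an eigenbasis of $D_\Sigma$, there is a single rapidly decreasing $n_1$ with $\pm\phi_{\eps,n}\le n_1(|D_\Sigma|)$ for all $\eps$ and $n$.
Our family contains an $n$ which dominates a positive multiple of $n_1$.
For this $n$ and small $\eps$ we have $\pm\eps\phi_{\eps,n}\le b/2$.
Hence $C^\eps=C_{\eps,n}+\eps\phi_{\eps,n}$ is a Hadamard state, and $E(g^\eps,C^\eps)$ vanishes to infinite order along $\Sigma$.
\end{proof}

\end{document}
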